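\documentclass[11pt,leqno]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{restated}[1]
 {\par\medskip\noindent\textbf{Theorem~\ref{#1}} (restated).\itshape}
 {\par\medskip}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Ent}{\mathbf{H}}
\newcommand{\Inf}{\mathbf{I}}
\newcommand{\PH}{\mathsf{PH}^{cc}}
\newcommand{\Pcc}{\mathsf{P}^{cc}}
\newcommand{\ACP}{\mathsf{AC}^0\circ\oplus}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\disc}{disc}

\title{The Rigidity of Low-Degree Polynomials}
\author{Claude}
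\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We characterize the low-degree polynomials whose communication matrices are
rigid. Let $P(x,y)$ be any polynomial of constant degree over $\F_2$, and let
$2^b$ be the number of distinct rows of $M_P=[(-1)^{P(x,y)}]_{x,y}$. We prove
that $M_P$ retains rank $2^{b^{\Omega(1)}}$ after a small constant fraction
of its entries are changed, over every field of characteristic other than $2$.
In particular, every Hadamard matrix of constant degree is rigid in Razborov's
sense. The recent rigidity theorem for the Walsh--Hadamard matrix is the case
of degree~$2$, and we reduce all other degrees to it. It follows that on
polynomials of constant degree, the communication polynomial hierarchy
collapses to deterministic one-way communication. We further obtain, for all
such polynomials, the conjecture of Akavia et al.\ on constant-depth circuits
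over parities, and the log-rank conjecture. The main ingredient is an
elementary theorem on the sumsets of polynomial images.
\end{abstract}

\section{Introduction}\label{sec:intro}

A matrix is \emph{rigid} if its rank remains high after many of its entries
are changed. The notion is due to Valiant~\cite{valiant}, who was interested
in linear circuits. Razborov~\cite{razborov89} identified a second range of
parameters, which governs communication complexity. A family of
$2^n\times2^n$ matrices is \emph{Razborov rigid} if a constant fraction of the
entries must be changed to bring the rank down to some threshold
$2^{(\log n)^{\omega(1)}}$. Razborov rigidity over a fixed finite field places
a Boolean function outside $\PH$, the communication polynomial hierarchy of
Babai, Frankl, and Simon~\cite{bfs}. This class consists of the functions of
$(x,y)$ that have constant-depth AND/OR formulas of quasipolynomial size whose
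leaves are indicators of rectangles.

Hadamard matrices have long been the standard candidates for
rigidity~\cite{kashin-razborov,lokam}. The spectral argument shows that
reducing any Hadamard matrix of order $N$ to real rank $r\leq N/2$ takes
$\Omega(N^2/r)$ changes~\cite{kashin-razborov}. This is a constant fraction of
the entries only when $r$ is constant. Very recently, Cao, Qi, and
Wang~\cite{cqw} proved Razborov rigidity for the Walsh--Hadamard matrix
\[
 H_n=\bigl[(-1)^{\langle x,y\rangle}\bigr]_{x,y\in\F_2^n},
\]
as did Kominers and Thaler (see~\cite[\S1.1]{wunderlich}). Their proofs use the
fact that $H_n$ is the character table of a group. They leave open whether
other Hadamard matrices, or more generally matrices of small discrepancy, are
rigid as well.

In this paper, we settle the question for all matrices of constant algebraic
degree. Every function $P\colon\F_2^n\times\F_2^n\to\F_2$ is a multilinear
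polynomial in $2n$ variables. We write
\[
 M_P=\bigl[(-1)^{P(x,y)}\bigr]_{x,y}
\]
and refer to the total degree of $P$ as the \emph{degree} of $M_P$. Thus,
$H_n$ has degree~$2$. Up to signs and repetitions of rows and columns, every
matrix of degree~$2$ is a Walsh--Hadamard matrix. No such normal form is
available in degree $3$ or higher, where the examples include the Hadamard
matrix $[(-1)^{f(x+y)}]_{x,y}$ of every cubic bent function $f$. We will see
that rigidity is nevertheless controlled by a single elementary quantity,
\[
 b(P)=\log_2\bigl(\text{number of distinct rows of }M_P\bigr).
\]
Observe that $M_P$ has rank at most $2^{b(P)}$ over every field. Moreover, $P$
has a deterministic protocol in which Alice names her row with
$\lceil b(P)\rceil$ bits and Bob announces the answer.

\subsection{Our results}

Our main result is that this trivial bound on the rank cannot be improved
much, even by changing a constant fraction of the entries. Throughout the
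paper, $d\geq2$ is an integer and
\[
 \delta_d=2^{-3d-10}.
\]

\begin{theorem}[rigidity]\label{thm:rigidity}
Let $P\colon\F_2^n\times\F_2^n\to\F_2$ have degree at most $d$, and let $\K$
be a field of characteristic other than $2$. If a matrix of rank $r$ over $\K$
agrees with $M_P$ on at least a $1-\delta_d$ fraction of the entries, then
\[
 b(P)\leq\bigl(2^{3d+5}\log_2 2r\bigr)^{2d^5}.
\]
\end{theorem}

In words, a matrix of constant degree is close to a matrix of quasipolynomial
rank only if it has quasipolynomial rank itself. The error $\delta_d$ must
decrease exponentially with $d$, and the exponent $2d^5$ cannot be replaced by
anything smaller than $d-1$; see Remark~\ref{rem:tight}.

\begin{corollary}\label{cor:hadamard}
Fix $d$ and a field of characteristic other than $2$. Every family of
$2^n\times2^n$ matrices of degree at most $d$ and discrepancy
$2^{-(\log n)^{\omega(1)}}$ is Razborov rigid. Every Hadamard matrix of degree
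at most $d$ retains rank $\exp\{\Omega(n^{1/(2d^5)})\}$ after a $\delta_d$
fraction of its entries are changed.
\end{corollary}

We do not resolve the question for Hadamard matrices of unrestricted degree,
which remains open. Theorem~\ref{thm:rigidity} uses the result of~\cite{cqw}
as a black box. Our own contribution is the following reduction, whose proof
is self-contained.

\begin{theorem}[reduction from inner product]\label{thm:reduction}
Let $P\colon\F_2^n\times\F_2^n\to\F_2$ have degree at most $d$, and let
$t\geq1$ be an integer with $b(P)\geq(64t)^{d^5}$. Then there are maps
$\alpha_1,\dots,\alpha_{2^d},\beta_1,\dots,\beta_{2^d}\colon\F_2^t\to\F_2^n$
such that
\[
 \langle u,v\rangle=\sum_{i=1}^{2^d}\sum_{j=1}^{2^d}
   P\bigl(\alpha_i(u),\beta_j(v)\bigr)
 \qquad\qquad(u,v\in\F_2^t).
\]
\end{theorem}

The reduction involves no communication and no randomness, and its number of
queries depends only on $d$. As a result, it transfers lower bounds from inner
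product to $P$ in a wide variety of models.

\paragraph{The polynomial hierarchy.}
By a \emph{rectangle circuit modulo $p$} we mean a circuit of unbounded fan-in
AND, OR, and $\mathrm{MOD}_p$ gates and NOT gates, whose inputs are indicators
of rectangles in $\F_2^n\times\F_2^n$. Its size is the total number of gates
and inputs.

\begin{theorem}[rectangle circuits]\label{thm:ph}
Let $P$ have degree at most $d$, and let $p$ be an odd prime. If a rectangle
circuit modulo $p$ of size $s\geq2$ and depth $h\geq1$ computes $P$ on at least
a $1-\delta_d$ fraction of the inputs, then
\[
 b(P)\leq(2^dp\log_2 s)^{O(hd^5)}.
\]
\end{theorem}

In particular, a polynomial of constant degree belongs to $\PH$ if and only if
it belongs to $\Pcc$. The theorem is also meaningful for growing degree. For
example, it excludes from $\PH$ every Hadamard matrix of degree at most
$(\log n)^{1/7}$.

\paragraph{Circuits over parities.}
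An $\ACP$ circuit is a constant-depth circuit of AND, OR, and NOT gates whose
inputs are parities of the variables. Akavia, Bogdanov, Guo, Kamath, and
Rosen~\cite{akavia} conjectured that every function with such a circuit of
polynomial size has a Fourier coefficient of magnitude
$2^{-(\log n)^{O(1)}}$. We prove a stronger statement for functions of
constant degree.

\begin{theorem}[circuits over parities]\label{thm:parity}
Let $f\colon\F_2^n\to\F_2$ have degree at most $d$. If an $\ACP$ circuit of
size $s\geq2$ and depth $h\geq1$ computes $f$ on at least a $1-\delta_d$
fraction of the inputs, then $f$ is a function of
$k\leq(2^d\log_2 s)^{O(hd^5)}$ parities. In particular, $(-1)^f$ has a Fourier
coefficient of magnitude at least $2^{-k/2}$.
\end{theorem}

\paragraph{Sign-rank and quantum communication.}
Finally, we show that for constant degree, the deterministic, quantum, and
unbounded-error communication complexities are all polynomially related to
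$b(P)$. This includes the log-rank conjecture for every polynomial $P(x,y)$ of
constant degree. Tsang, Wong, Xie, and Zhang~\cite{twxz} proved that conjecture
for constant-degree polynomials of the form $f(x+y)$. See
Section~\ref{sec:logrank} for the statements.

\subsection{Our techniques}

The rows of the inner product function form a linear space, and so do its
columns. The rows of $P$ form only the image of a polynomial map, namely
$x\mapsto P(x,\cdot)$. We close this gap by proving that if a polynomial map
of degree $d$ has a large image $A$, then the sums of $2^d$ elements of $A$
cover a large subspace. One application of this result linearizes the rows of
$P$, and a second linearizes the columns.

Results that find subspaces in sumsets, such as the Bogolyubov--Ruzsa
lemma~\cite{sanders}, require $A$ to be dense or to have small doubling. A
polynomial image need not have either property. We argue instead by a
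dichotomy. If some derivative of the map still has a large image, we pass to
that derivative, which has lower degree and takes values in $A+A$. Otherwise,
an entropy argument shows that the second derivatives, in all directions
together, take few values. The restriction of the map to a small subspace then
has few possible nonlinear parts and many possible linear parts. We find two
restrictions that share the nonlinear part, and their sum is an injective
linear map.

\subsection{Organization}

Section~\ref{sec:prelim} collects the facts that we use.
Sections~\ref{sec:image} and~\ref{sec:sumsets} are concerned with the image of
a polynomial map and its sumsets. We derive the reduction in
Section~\ref{sec:reduction} and the rigidity theorem in
Section~\ref{sec:rigidity}. The applications occupy
Sections~\ref{sec:ph}--\ref{sec:logrank}, and Section~\ref{sec:related}
discusses related work.

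\section{Preliminaries}\label{sec:prelim}

Logarithms are to base $2$. The constants in $O(\cdot)$ are absolute unless
other parameters have been declared fixed. For a nonempty subset $A$ of a
vector space over $\F_2$, we let $m\cdot A$ denote the set of sums of exactly
$m$ elements of $A$, with repetitions allowed. Since $a+a=0$, we have
$m\cdot A\subseteq(m+2)\cdot A$.

Selecting and repeating rows and columns of a matrix does not increase its
rank. The rank of an entrywise product of matrices is at most the product of
their ranks. We use both facts without further mention.

The \emph{sign-rank} of a sign matrix $M$ is the least rank of a real matrix
$B$ with $M_{xy}B_{xy}>0$ for all $x,y$. The \emph{discrepancy} of $M$ is
\[
 \disc(M)=\min_\mu\;\max_{S,T}\;
 \Bigl|\sum_{x\in S}\sum_{y\in T}\mu(x,y)M_{xy}\Bigr|,
\]
where $\mu$ ranges over probability distributions on the entries. Since $M_P$
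can be partitioned into at most $2^{b(P)+1}$ monochromatic rectangles,
\begin{equation}\label{eq:disc}
 \disc(M_P)\geq2^{-b(P)-1}.
\end{equation}
We write $D(P)$ for the deterministic communication complexity of $P$, and
$Q^*(P)$ for its quantum communication complexity with prior entanglement and
error $1/3$.

\subsection{Polynomial maps}

Let $W$ be a finite-dimensional vector space over $\F_2$. A map
$\psi\colon\F_2^n\to W$ has \emph{degree at most $d$} if
\[
 \psi(x)=\sum_{|S|\leq d}w_S\prod_{i\in S}x_i
\]
for some vectors $w_S\in W$. Composition with affine maps, on either side,
preserves this property. We write $\im\psi$ for the image of $\psi$. The
\emph{derivative} of $\psi$ in direction $g\in\F_2^n$ is
\[
 \Delta_g\psi(x)=\psi(x+g)+\psi(x).
\]
Differentiation lowers the degree, so every derivative of order $d$ is constant
and every derivative of order $d+1$ is zero. We need three standard properties
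of Reed--Muller codes; see, e.g.,~\cite{akklr} for the third. Each extends from
$\F_2$ to $W$ coordinate by coordinate.

\begin{proposition}\label{prop:rm}
Let $\psi\colon\F_2^n\to W$ have degree at most $d$.
\begin{enumerate}
\item[\rm(i)] The map $\psi$ is determined by its values on the vectors of
Hamming weight at most $d$.
\item[\rm(ii)] If $\psi\not\equiv0$, then $\psi$ is nonzero on at least a
$2^{-d}$ fraction of $\F_2^n$.
\item[\rm(iii)] For all $x,g_1,\dots,g_{d+1}\in\F_2^n$,
\[
 \psi(x)=\sum_{\varnothing\ne S\subseteq\{1,\dots,d+1\}}
   \psi\Bigl(x+\sum_{i\in S}g_i\Bigr).
\]
When $x$ is fixed and the $g_i$ are independent and uniform, each of the
$2^{d+1}-1$ arguments on the right is uniformly distributed.
\end{enumerate}
\end{proposition}

\subsection{Entropy}

We write $\Ent$ for Shannon entropy and $\Inf$ for mutual information. All
random variables in this paper take finitely many values.

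\begin{proposition}\label{prop:entropy}
If $G$ and $G'$ are independent, then every random variable $Z$ satisfies
\[
 \Ent(Z)\leq\Ent(Z\mid G)+\Ent(Z\mid G').
\]
\end{proposition}

\begin{proof}
Independence gives $\Inf(Z;G'\mid G)=\Inf(Z,G;G')\geq\Inf(Z;G')$. Hence
\[
 \Inf(Z;G)+\Inf(Z;G')\leq\Inf(Z;G,G')\leq\Ent(Z).
\]
The left-hand side equals $2\Ent(Z)-\Ent(Z\mid G)-\Ent(Z\mid G')$.
\end{proof}

\subsection{Lower bounds for inner product}

The following results enter only in
Sections~\ref{sec:rigidity}--\ref{sec:logrank}. The proof of the first rests on
a theorem of OpenAI about the asymptotic spectrum of tensors, as described
in~\cite[\S2]{cqw}.

\begin{theorem}[{Cao, Qi, and Wang~\cite[Thm.~1.1]{cqw}}]\label{thm:cqw}
Let $\K$ be a field of characteristic other than $2$, and let $t\geq100$. Every
matrix over $\K$ of rank at most $2^{\sqrt t}$ differs from $H_t$ on more than
a $1/512$ fraction of the entries.
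\end{theorem}

\begin{theorem}[Forster~\cite{forster}]\label{thm:forster}
The sign-rank of $H_t$ is at least $2^{t/2}$.
\end{theorem}

\begin{theorem}[Cleve, van Dam, Nielsen, and Tapp~\cite{cdnt}]\label{thm:cdnt}
Every quantum protocol with prior entanglement that computes the inner product
on $\F_2^t\times\F_2^t$ with error $1/3$ has cost $\Omega(t)$.
\end{theorem}

\section{The image of a polynomial map}\label{sec:image}

There are three natural ways to measure the range of a map: the entropy of its
value at a random point, the logarithm of the number of its values, and the
dimension of their span. For arbitrary maps, these quantities can be
exponentially far apart. We show in this section that they are close for maps
of low degree, starting with the first two.

\begin{lemma}[entropy versus image]\label{lem:entropy}
Let $\psi\colon\F_2^n\to W$ have degree at most $d$, and let $X$ be uniform on
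$\F_2^n$. Then
\[
 \log|\im\psi|\leq4^{d+1}\,\Ent(\psi(X)).
\]
\end{lemma}

\begin{proof}
Put $\eta=\Ent(\psi(X))$ and $\lambda=2^{d+1}$. If $\eta=0$, then $\psi$ is
constant and there is nothing to prove. Otherwise, consider the set of likely
values
\[
 A=\bigl\{w\in W:\Pr[\psi(X)=w]\geq2^{-\lambda\eta}\bigr\}.
\]
Clearly $|A|\leq2^{\lambda\eta}$. Since $\eta$ is the expectation of
$\log(1/\Pr[\psi(X)=w])$ when $w$ is distributed as $\psi(X)$, Markov's
inequality gives $\Pr[\psi(X)\notin A]\leq1/\lambda$.

Fix any $x\in\F_2^n$. Proposition~\ref{prop:rm}(iii) expresses $\psi(x)$ as a
sum of $\lambda-1$ random variables, each distributed as $\psi(X)$. By the
union bound, all of them lie in $A$ with positive probability. Therefore
$\im\psi\subseteq(\lambda-1)\cdot A$, and
$\log|\im\psi|\leq(\lambda-1)\lambda\eta\leq4^{d+1}\eta$.
\end{proof}

For the second comparison, we restrict the map to a random affine subspace
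whose dimension slightly exceeds $\log|\im\psi|$.

\begin{lemma}[image versus span]\label{lem:span}
Let $\psi\colon\F_2^n\to W$ have degree at most $d$. Then
\[
 \dim\Span(\im\psi)\leq\bigl(\log|\im\psi|+d+3\bigr)^d.
\]
\end{lemma}

\begin{proof}
Put $s=\lceil\log|\im\psi|\rceil+d+1$, and let $\ell\colon\F_2^s\to\F_2^n$ be a
uniformly random affine map. The $2^s$ points $\ell(u)$ are uniform and
pairwise independent. For $w\in\im\psi$, let $\pi_w$ be the fraction of
$\F_2^n$ on which $\psi$ equals $w$. By Chebyshev's inequality,
\[
 \Pr_\ell\bigl[w\notin\im(\psi\circ\ell)\bigr]\leq\frac1{2^s\pi_w}.
\]
Multiplying by $\pi_w$ and summing over $w$, we see that some choice of $\ell$
satisfies
\begin{equation}\label{eq:missed}
 \Pr_x\bigl[\psi(x)\notin\im(\psi\circ\ell)\bigr]
 \leq\frac{|\im\psi|}{2^s}<2^{-d}.
\end{equation}

Fix this $\ell$, and let $U$ be the span of the coefficients of the polynomial
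map $\psi\circ\ell$. Then $U$ contains $\im(\psi\circ\ell)$, and
\[
 \dim U\leq\binom s0+\binom s1+\cdots+\binom sd\leq(s+1)^d.
\]
The composition of $\psi$ with the quotient map $W\to W/U$ has degree at most
$d$. By~\eqref{eq:missed} and Proposition~\ref{prop:rm}(ii), it vanishes
identically. Thus $\im\psi\subseteq U$, which completes the proof.
\end{proof}

\section{Subspaces in sumsets of polynomial images}\label{sec:sumsets}

We now turn to the main ingredient of the reduction. The next lemma treats a
map whose image is much larger than the image of any of its derivatives.

\begin{lemma}\label{lem:step}
Let $\psi\colon\F_2^n\to W$ have degree at most $d$, and put
$\kappa=\max_g\log|\im\Delta_g\psi|$. If an integer $t\geq1$ satisfies
\begin{equation}\label{eq:gap}
 \log|\im\psi|>4^{d+2}\,t^d\kappa+t,
\end{equation}
then $2\cdot\im\psi$ contains a linear subspace of dimension $t$.
\end{lemma}

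\begin{proof}
We first count the values of the second derivatives. Define
\[
 \Phi(x,g,g')=\psi(x+g+g')+\psi(x+g)+\psi(x+g')+\psi(x).
\]
This is a map of degree at most $d$ on $\F_2^{3n}$. Since
$\Phi(x,g,g')=\Delta_g\psi(x+g')+\Delta_g\psi(x)$, it takes at most
$2^{2\kappa}$ values once $g$ is fixed. By symmetry, the same is true once $g'$
is fixed. For independent and uniform $X,G,G'$,
Proposition~\ref{prop:entropy} now gives $\Ent(\Phi(X,G,G'))\leq4\kappa$. By
Lemma~\ref{lem:entropy},
\begin{equation}\label{eq:second}
 \log|\im\Phi|\leq4^{d+2}\kappa.
\end{equation}

Next, for a tuple $z=(z_1,\dots,z_t)$ of vectors in $\F_2^n$, define the
\emph{nonlinear part} of $\psi$ along $z$ to be the map $N_z\colon\F_2^t\to W$
given by
\begin{equation}\label{eq:nonlinear}
 N_z(u)=\psi\Bigl(\sum_{i=1}^tu_iz_i\Bigr)+\psi(0)
   +\sum_{i=1}^tu_i\bigl(\psi(z_i)+\psi(0)\bigr).
\end{equation}
It has degree at most $d$ and vanishes on the vectors of weight $0$ and $1$. We
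claim that there are at most $|\im\Phi|^{t^d}$ distinct maps $N_z$. Indeed, let
$u$ have weight at least $2$, and let $i\ne j$ be two positions in its support.
Write $u=u'+e_i+e_j$, where $e_i,e_j$ are the standard basis vectors. The affine
terms in~\eqref{eq:nonlinear} cancel in a second difference, so that
\[
 N_z(u)+N_z(u'+e_i)+N_z(u'+e_j)+N_z(u')
 =\Phi\Bigl(\sum_{l=1}^tu'_lz_l,\;z_i,\;z_j\Bigr).
\]
Hence, given the values of $N_z$ on the vectors of smaller weight, there are at
most $|\im\Phi|$ possibilities for $N_z(u)$. At most $t^d$ vectors $u$ have
weight between $2$ and $d$. The claim follows by
Proposition~\ref{prop:rm}(i).

It remains to find two suitable tuples with the same nonlinear part. Put
$m=|\im\psi|$, and fix a set $Z\subseteq\F_2^n$ of size $m$ on which $\psi$ is
injective. By the claim, there is a set $C\subseteq Z^t$ of tuples with a common
nonlinear part such that
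\begin{equation}\label{eq:class}
 |C|\geq\frac{m^t}{|\im\Phi|^{t^d}}>2^tm^{t-1},
\end{equation}
where the last step uses~\eqref{eq:gap} and~\eqref{eq:second}. Fix $z\in C$. For
each nonzero $u\in\F_2^t$, the equation
\[
 \sum_{i=1}^tu_i\bigl(\psi(z_i)+\psi(z'_i)\bigr)=0
\]
has at most $m^{t-1}$ solutions $z'\in Z^t$. This is because any coordinate
$z'_i$ with $u_i=1$ is determined by the other coordinates. In view
of~\eqref{eq:class}, some $z'\in C$ satisfies none of these $2^t-1$ equations.
In other words, the vectors $w_i=\psi(z_i)+\psi(z'_i)$ are linearly independent.

Finally, the identity $N_z=N_{z'}$ reads
\[
 \sum_{i=1}^tu_iw_i=\psi\Bigl(\sum_{i=1}^tu_iz_i\Bigr)
   +\psi\Bigl(\sum_{i=1}^tu_iz'_i\Bigr)
 \qquad\qquad(u\in\F_2^t).
\]
Thus the span of $w_1,\dots,w_t$ is contained in $2\cdot\im\psi$.
\end{proof}

Applying the lemma to the derivatives of every order gives the main result of
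this section.

\begin{theorem}[sumsets of polynomial images]\label{thm:sumset}
Let $\phi\colon\F_2^n\to W$ have degree at most $d$, and let $t\geq1$ be an
integer with
\[
 \log|\im\phi|\geq(16t)^{d^2}.
\]
Then $2^d\cdot\im\phi$ contains a linear subspace of dimension $t$.
\end{theorem}

\begin{proof}
Suppose that no such subspace exists. For $j=0,1,\dots,d$, put
\[
 \kappa_j=\max_{g_1,\dots,g_j}\,
   \log\bigl|\im\Delta_{g_1}\cdots\Delta_{g_j}\phi\bigr|.
\]
Then $\kappa_0=\log|\im\phi|$ and $\kappa_d=0$. If $\psi$ is a derivative of
$\phi$ of order $j\leq d-1$, then
\[
 2\cdot\im\psi\;\subseteq\;2^{j+1}\cdot\im\phi\;\subseteq\;2^d\cdot\im\phi.
\]
So $\psi$ must violate~\eqref{eq:gap}. Writing $L=4^{d+2}t^d$, we conclude that
$\kappa_j\leq L\kappa_{j+1}+t$ for $j=0,1,\dots,d-1$. Therefore,
\[
 \kappa_0\leq t\,(1+L+\cdots+L^{d-1})<2tL^{d-1}\leq L^d.
\]
Since $d\geq2$, we have $L\leq(16t)^d$. Hence $\kappa_0<(16t)^{d^2}$, contrary
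to the hypothesis.
\end{proof}

\section{Reduction from inner product}\label{sec:reduction}

We now apply Theorem~\ref{thm:sumset} twice, once on each side of the matrix.
Lemma~\ref{lem:span} ensures that many distinct columns survive the first
application.

\begin{restated}{thm:reduction}
Let $P\colon\F_2^n\times\F_2^n\to\F_2$ have degree at most $d$, and let
$t\geq1$ be an integer with $b(P)\geq(64t)^{d^5}$. Then there are maps
$\alpha_1,\dots,\alpha_{2^d},\beta_1,\dots,\beta_{2^d}\colon\F_2^t\to\F_2^n$
such that
\begin{equation}\label{eq:reduction}
 \langle u,v\rangle=\sum_{i=1}^{2^d}\sum_{j=1}^{2^d}
   P\bigl(\alpha_i(u),\beta_j(v)\bigr)
 \qquad\qquad(u,v\in\F_2^t).
\end{equation}
\end{restated}

\begin{proof}
Put $k=(32t)^{d^3}$. Let $W$ be the space of functions $\F_2^n\to\F_2$ of degree
at most $d$, and define $\phi\colon\F_2^n\to W$ by $\phi(x)=P(x,\cdot)$. This map
has degree at most $d$, and
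\[
 \log|\im\phi|=b(P)\geq(64t)^{d^5}\geq16^{d^2}(32t)^{d^5}=(16k)^{d^2}.
\]
By Theorem~\ref{thm:sumset}, there is a subspace $V\subseteq2^d\cdot\im\phi$ of
dimension $k$.

Fix a basis $q_1,\dots,q_k$ of $V$, and define $\psi\colon\F_2^n\to\F_2^k$ by
\[
 \psi(y)=(q_1(y),\dots,q_k(y)).
\]
This map also has degree at most $d$. Its image spans $\F_2^k$ because the
functions $q_i$ are linearly independent. We claim that
$\log|\im\psi|\geq(16t)^{d^2}$. Otherwise, Lemma~\ref{lem:span} would give
\[
 k\leq\bigl((16t)^{d^2}+d+3\bigr)^d\leq2^d(16t)^{d^3}<k.
\]
A second application of Theorem~\ref{thm:sumset} thus yields linearly
independent vectors $w_1,\dots,w_t\in\F_2^k$ whose span is contained in
$2^d\cdot\im\psi$. Choose $a_1,\dots,a_t\in\F_2^k$ so that
$\langle a_l,w_{l'}\rangle$ is $1$ for $l=l'$ and $0$ otherwise.

For $u,v\in\F_2^t$, put $a(u)=\sum_lu_la_l$ and $w(v)=\sum_lv_lw_l$. The function
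$y\mapsto\langle a(u),\psi(y)\rangle$ belongs to $V$. Hence we can select points
$\alpha_i(u)$ with
\begin{equation}\label{eq:rows}
 \langle a(u),\psi(y)\rangle=\sum_{i=1}^{2^d}P(\alpha_i(u),y)
 \qquad\qquad(y\in\F_2^n).
\end{equation}
Likewise, we can select points $\beta_j(v)$ with
\begin{equation}\label{eq:columns}
 w(v)=\sum_{j=1}^{2^d}\psi(\beta_j(v)).
\end{equation}
Since $\langle u,v\rangle=\langle a(u),w(v)\rangle$,
equation~\eqref{eq:reduction} follows from~\eqref{eq:rows}
and~\eqref{eq:columns}.
\end{proof}

\section{Rigidity of low-degree matrices}\label{sec:rigidity}

The queries in~\eqref{eq:reduction} may touch only a tiny part of $M_P$, and all
of that part might have been changed. Self-correction lets us spread the queries
uniformly over the matrix.

\begin{restated}{thm:rigidity}
Let $P\colon\F_2^n\times\F_2^n\to\F_2$ have degree at most $d$, and let $\K$
be a field of characteristic other than $2$. If a matrix of rank $r$ over $\K$
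agrees with $M_P$ on at least a $1-\delta_d$ fraction of the entries, then
\[
 b(P)\leq\bigl(2^{3d+5}\log 2r\bigr)^{2d^5}.
\]
\end{restated}

\begin{proof}
Let $B$ be the matrix in question, and note that $r\geq1$. Put
\[
 q=2^{3d+1},\qquad t=\bigl\lceil(q\log2r)^2\bigr\rceil.
\]
Then $t\geq100$ and $r^q\leq2^{\sqrt t}$. Moreover,
$64t\leq128(q\log2r)^2\leq(2^{3d+5}\log2r)^2$. It therefore suffices to derive a
contradiction from the assumption that $b(P)\geq(64t)^{d^5}$.

Take maps $\alpha_i,\beta_j$ as in Theorem~\ref{thm:reduction}. Pick
$(g_1,g'_1),\dots,(g_{d+1},g'_{d+1})$ independently and uniformly from
$\F_2^n\times\F_2^n$, and abbreviate $g_S=\sum_{l\in S}g_l$ and
$g'_S=\sum_{l\in S}g'_l$. By~\eqref{eq:reduction} and
Proposition~\ref{prop:rm}(iii),
\begin{equation}\label{eq:product}
 H_t(u,v)=\prod_{i,j=1}^{2^d}\;\;
   \prod_{\varnothing\ne S\subseteq\{1,\dots,d+1\}}
   M_P\bigl(\alpha_i(u)+g_S,\;\beta_j(v)+g'_S\bigr).
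\end{equation}
The number of factors is $4^d(2^{d+1}-1)<q$.

Let $\widetilde H$ be the matrix defined by the right-hand side
of~\eqref{eq:product}, with $B$ in place of $M_P$. For every outcome of the random
choices, each factor has rank at most $r$ as a matrix in $(u,v)$. Thus
\[
 \rk\widetilde H\leq r^q\leq2^{\sqrt t}.
\]
On the other hand, for fixed $(u,v)$ each factor is a uniformly random entry of
$B$. By the union bound,
\[
 \Pr\bigl[\widetilde H(u,v)\ne H_t(u,v)\bigr]\leq q\,\delta_d=\frac1{512}.
\]
For some outcome, then, $\widetilde H$ differs from $H_t$ on at most a $1/512$
fraction of the entries. This contradicts Theorem~\ref{thm:cqw}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hadamard}]
By~\eqref{eq:disc}, discrepancy $2^{-(\log n)^{\omega(1)}}$ forces
$b(P)=(\log n)^{\omega(1)}$. The rows of a Hadamard matrix are distinct, so that
$b(P)=n$ in that case. Both claims now follow from Theorem~\ref{thm:rigidity}.
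\end{proof}

\begin{remark}\label{rem:tight}
Both parameters of Theorem~\ref{thm:rigidity} have to depend on $d$. As to the
error, the degree-$d$ polynomial
\[
 P(x,y)=x_1\cdots x_{d-2}\sum_{i=d-1}^nx_iy_i
\]
has $b(P)=n-d+2$. Yet $M_P$ differs from the all-ones matrix on less than a
$2^{1-d}$ fraction of the entries. As to the exponent, let Alice have one variable
$x_S$ for each set $S\subseteq\{1,\dots,k\}$ of size $d-1$, and consider
\[
 P(x,y)=\sum_Sx_S\prod_{i\in S}y_i.
\]
Here $b(P)=\binom k{d-1}$, while $M_P$ has rank at most $2^k$.
\end{remark}

\section{Application: the communication polynomial hierarchy}\label{sec:ph}

We pass from rigidity to circuits by Razborov's argument~\cite{razborov89}. It uses
the following form of the approximation lemma of Razborov~\cite{razborov87} and
Smolensky~\cite{smolensky}.

\begin{lemma}[Razborov; Smolensky]\label{lem:rs}
Let $p$ be prime, and let $C$ be a circuit of size $s$ and depth $h$ with AND, OR,
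NOT, and $\mathrm{MOD}_p$ gates. For every integer $\ell\geq1$ and every
distribution on the inputs, some polynomial over $\F_p$ of degree at most
$((p-1)\ell)^h$ agrees with $C$ with probability at least $1-s2^{-\ell}$.
\end{lemma}

\begin{restated}{thm:ph}
Let $P$ have degree at most $d$, and let $p$ be an odd prime. If a rectangle
circuit modulo $p$ of size $s\geq2$ and depth $h\geq1$ computes $P$ on at least
a $1-\delta_d$ fraction of the inputs, then
\[
 b(P)\leq(2^dp\log s)^{O(hd^5)}.
\]
\end{restated}

\begin{proof}
Let $C$ be the given circuit, and let $t\geq100$ be any integer with
$b(P)\geq(64t)^{d^5}$. It suffices to show that $t\leq(2^dp\log s)^{O(h)}$.

Put $q=2^{3d+1}$ and $q'=4^d(2^{d+1}-1)$. Apply Lemma~\ref{lem:rs} with
$\ell=\lceil\log s\rceil+4d+11$, under the distribution that uniform $(x,y)$
induces on the inputs of $C$. We obtain a polynomial $R$ over $\F_p$ of degree
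$e\leq(p\ell)^h$ in the rectangle indicators, which differs from $C$ with
probability at most $2^{-4d-11}=2^{-d-1}\delta_d$. Every monomial of $R$ is the
indicator of a rectangle, and there are at most $(s+1)^e$ monomials, counting the
constant one. Hence the matrix $B=[1-2R(x,y)]_{x,y}$ has rank at most $(s+1)^e$
over $\F_p$. It differs from $M_P$ on at most a $(1+2^{-d-1})\delta_d$ fraction of
the entries.

Now substitute $B$ for $M_P$ in~\eqref{eq:product}, which has $q'$ factors. The
resulting matrix has rank at most $(s+1)^{eq}$. Its expected fraction of
disagreements with $H_t$ is at most
\[
 q'(1+2^{-d-1})\,\delta_d=q\,(1-2^{-d-1})(1+2^{-d-1})\,\delta_d<\frac1{512}.
\]
Theorem~\ref{thm:cqw} over $\F_p$ gives $\sqrt t<q\,(p\ell)^h\log(s+1)$, as
required.
\end{proof}

\begin{corollary}\label{cor:collapse}
A family of polynomials $P_n$ of constant degree belongs to $\PH$ if and only if
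$b(P_n)\leq(\log n)^{O(1)}$, and in that case it belongs to $\Pcc$. Furthermore, no
family of $2^n\times2^n$ Hadamard matrices of degree at most $(\log n)^{1/7}$
belongs to $\PH$.
\end{corollary}

\begin{proof}
Membership in $\PH$ provides circuits as in Theorem~\ref{thm:ph}, with $p=3$,
$h=O(1)$, and $\log s\leq(\log n)^{O(1)}$. As a result,
\begin{equation}\label{eq:logb}
 b(P_n)\leq2^{O(d^6+d^5\log\log n)}.
\end{equation}
For constant $d$, this is polylogarithmic in $n$. Conversely,
$D(P_n)\leq b(P_n)+2$ and $\Pcc\subseteq\PH$. For $d\leq(\log n)^{1/7}$, the
right-hand side of~\eqref{eq:logb} is $n^{o(1)}$, whereas a Hadamard matrix has
$b(P_n)=n$.
\end{proof}

\section{Application: constant-depth circuits over parities}\label{sec:parity}

When $P(x,y)=f(x+y)$, the quantity $b(P)$ is the number of parities on which $f$
depends. This turns Theorem~\ref{thm:ph} into a structural result about ordinary
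circuits.

\begin{restated}{thm:parity}
Let $f\colon\F_2^n\to\F_2$ have degree at most $d$. If an $\ACP$ circuit of
size $s\geq2$ and depth $h\geq1$ computes $f$ on at least a $1-\delta_d$
fraction of the inputs, then $f$ is a function of
$k\leq(2^d\log s)^{O(hd^5)}$ parities. In particular, $(-1)^f$ has a Fourier
coefficient of magnitude at least $2^{-k/2}$.
\end{restated}

\begin{proof}
Put $P(x,y)=f(x+y)$, a polynomial of degree at most $d$. Each parity
$\langle a,x+y\rangle$ is the OR of two rectangle indicators. Since $x+y$ is
uniform for uniform $(x,y)$, we obtain a rectangle circuit of size at most $3s$ and
depth at most $h+1$ that computes $P$ on a $1-\delta_d$ fraction of the inputs. By
Theorem~\ref{thm:ph} with $p=3$, the number $k=b(P)$ obeys the claimed bound.

Two rows $x,x'$ of $M_P$ coincide precisely when $x+x'$ lies in the subspace
\[
 U=\{a\in\F_2^n: f(z+a)=f(z)\text{ for all }z\}.
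\]
Thus $U$ has codimension $k$. Since $f$ is constant on the cosets of $U$, it is a
function of $k$ parities. Finally, $(-1)^f$ has at most $2^k$ nonzero Fourier
coefficients, and their squares sum to $1$.
\end{proof}

\section{Low-degree polynomials and the log-rank conjecture}\label{sec:logrank}

The log-rank conjecture asserts that deterministic communication complexity is
bounded by a polynomial in the logarithm of the real rank. For constant degree, we
can replace the rank by the sign-rank, whose logarithm is the unbounded-error
communication complexity up to an additive constant~\cite{paturi-simon}. The
results of this section do not depend on Theorem~\ref{thm:cqw}.

\begin{theorem}\label{thm:logrank}
Let $P\colon\F_2^n\times\F_2^n\to\F_2$ have degree at most $d$, and let $r$ be the
sign-rank of $M_P$. Then
\begin{align}
 D(P)-2\leq b(P)&\leq\bigl(2^{2d+7}\log2r\bigr)^{d^5},\label{eq:signrank}\\
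 b(P)&\leq\bigl(2^d(1+Q^*(P))\bigr)^{O(d^5)}.\label{eq:quantum}
\end{align}
In particular, polynomials of constant degree satisfy the log-rank conjecture.
\end{theorem}

\begin{proof}
The first inequality in~\eqref{eq:signrank} comes from the one-way protocol of
Section~\ref{sec:intro}. Let $t\geq1$ be any integer with $b(P)\geq(64t)^{d^5}$, and
take maps $\alpha_i,\beta_j$ as in Theorem~\ref{thm:reduction}.

If a real matrix $B$ of rank $r$ has the signs of $M_P$, then the matrix
$[\prod_{i,j}B(\alpha_i(u),\beta_j(v))]_{u,v}$ has the signs of $H_t$ and has rank
at most $r^{4^d}$. Theorem~\ref{thm:forster} gives $t\leq2\cdot4^d\log r$. Hence the
assumption on $t$ fails for $t=\lfloor2\cdot4^d\log r\rfloor+1$, which
proves~\eqref{eq:signrank}.

Next, Alice and Bob can evaluate each of the $4^d$ terms in~\eqref{eq:reduction}
with error $4^{-d}/3$ by running an optimal quantum protocol for $P$ a total of
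$O(d)$ times. Theorem~\ref{thm:cdnt} gives $t\leq O(d\,4^d(1+Q^*(P)))$, which
proves~\eqref{eq:quantum}.
\end{proof}

\section{Related work}\label{sec:related}

The rigidity of the Walsh--Hadamard matrix has a long history, which is surveyed
in~\cite{cqw}. Alman and Williams~\cite{alman-williams} showed that $H_n$ is within
any constant fraction of the entries of a matrix of rank $2^{O(\sqrt n\log n)}$.
Thus a polynomial loss in Theorem~\ref{thm:rigidity} is unavoidable already for
$d=2$. Alman~\cite{alman} proved a constant-fraction lower bound at rank
$\Omega(n^2)$ over $\F_3$, shortly before the appearance of Theorem~\ref{thm:cqw}.

Cao, Qi, and Wang~\cite{cqw} extend Theorem~\ref{thm:cqw} to the character tables
of finite abelian groups and to Kronecker products of invertible $2\times2$
matrices without zero entries. Wunderlich~\cite{wunderlich} proves an analogue for
integer matrices of bounded height that approximate $H_n$ in sign. In each of these
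results, the matrix comes with a bilinear or tensor-product structure that the
proof exploits. Theorem~\ref{thm:reduction} creates such a structure from a bound
on the degree and a count of the rows.

Tsang, Wong, Xie, and Zhang~\cite{twxz} proved the log-rank conjecture for
$f(x+y)$ with $f$ of constant degree. Like ours, their proof is an induction on the
degree through derivatives. It works with the Fourier spectrum of $f$ and produces
a parity decision tree, with an exponent that is linear in $d$.
Theorem~\ref{thm:logrank} has a larger exponent. On the other hand, it applies to
arbitrary polynomials $P(x,y)$, assumes only a bound on the sign-rank, and yields a
one-way protocol.

Several of our tools have precedents. Derivatives are the standard means of
analyzing low-degree polynomials, as in the work of Bogdanov and
Viola~\cite{bogdanov-viola} and of Kaufman and Lovett~\cite{kaufman-lovett}. The
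restriction in Lemma~\ref{lem:span} is close in spirit to the input reduction for
polynomial sources of Chattopadhyay, Goodman, and Gurumukhani~\cite{cgg}. The use of
a random self-reduction to spread the errors of a low-rank approximation appears
in~\cite{alman-williams}. We are not aware of an earlier version of
Theorem~\ref{thm:sumset}.

Our method needs $2^{\Theta(d)}$ queries and therefore says nothing once the degree
reaches order $\log n$. For this reason it does not extend to arbitrary Hadamard
matrices, nor to the full conjecture of Akavia et al.

\end{document}
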